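# Stochastic optimal transport in Sobolev spaces for computing multivariate quantiles in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal transport map between two strongly log-concave and log-smooth probability measures on $\mathbb R^d$, given by their potentials, can be computed at a cost that is not exponential in $d$. This map is the Monge–Kantorovich quantile function of the second measure with respect to the first. If $\kappa$ is the product of their condition numbers, a stochastic gradient algorithm evaluates the map with $L^2$ error $\eta\sqrt d$ in expected time $(\kappa d/\eta)^{O(\kappa\log(2/\eta))}$. For fixed $\kappa$, any inverse polynomial accuracy is thus reached in time $d^{O(\log d)}$, for the map as well as for the Wasserstein distance. The algorithm rests on an unconstrained variational principle whose condition number is $\kappa$ in every dimension, and on a preconditioner that is a Markov kernel. A second algorithm, based on entropic regularization, uses a number of gradient evaluations that depends only on $\kappa$ and $\eta$. We also show that methods which compute the whole map in advance, from samples or from the potentials, need exponential time to reach high accuracy.

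## 1 Introduction

On the real line, the quantile function of a law $\nu$ is the nondecreasing map that sends the uniform distribution onto $\nu$. The Monge–Kantorovich (MK) quantiles of [9, 17] carry this description over to $\mathbb R^d$. One fixes an absolutely continuous reference measure $\mu$, for instance the standard Gaussian as in [13]. The quantile function of $\nu$ is then Brenier's optimal transport (OT) map [5],

$$
Q=\operatorname*{argmin}_{T\,:\,T\#\mu=\nu}\ \int|T(x)-x|^2\,d\mu(x).
$$

It is the gradient of a convex function, its inverse is the rank map, and the value of the minimum is $W_2^2(\mu,\nu)$.

Bercu, Bigot and Thurin [4] estimate an entropic approximation of $Q$ by a preconditioned stochastic gradient descent on the Fourier coefficients of a dual potential. They observe that their grid grows exponentially with $d$, and that $d=10$ is already difficult. They leave open both the high-dimensional setting and the rate of convergence. The obstacle is not specific to their method. Even for the log-concave measures that can be sampled in polynomial time, we know of no algorithm that provably computes $Q$, or $W_2(\mu,\nu)$, to inverse polynomial accuracy in time subexponential in $d$.

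This paper gives such an algorithm. Let $\mu=e^{-U}dx$ and $\nu=e^{-V}dy$ be strongly log-concave and log-smooth. Suppose that the potentials can be evaluated up to additive constants, as is the case for a Bayesian posterior or a fitted model. We construct a random map $\widehat Q$ such that

$$
\mathbb E\int|\widehat Q-Q|^2\,d\mu\le\eta^2d,
$$

and whose evaluation at a point drawn from $\mu$ has expected cost

$$
(\kappa d/\eta)^{C\kappa\log(2/\eta)}.
$$

Here $C$ is a universal constant. The dimension appears in the base of this bound and not in its exponent.

As in [4], we run a preconditioned stochastic gradient descent in a function space. Three things are different.

1. We replace the Kantorovich dual by a functional of the vector field itself. It is strongly convex and smooth on the whole Sobolev space $H^1(\mu)$, with condition number $\kappa$, and $Q$ is its unconstrained minimizer. So $O(\kappa\log(2/\eta))$ iterations suffice.
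2. After a Gaussian smoothing, the Sobolev preconditioner is exactly a Markov kernel that we can simulate. Monte Carlo averages then replace the Fourier transform.
3. The iterates are never tabulated. A value of one iterate is computed on demand from polynomially many values of the previous one.

### 1.1 Relation to previous works

#### 1.1.1 Comparison to other algorithms for solving OT

Discrete OT between $n$ points can be solved in time $n^{2+o(1)}$ [8], but an accurate discretization of $\mu$ and $\nu$ needs exponentially many points. The semi-discrete algorithms of [1] run in time $n^{O(d)}\log(1/\eta)$, or nearly linearly in $n$ with a factor $\eta^{-O(d)}$. High-precision semi-discrete OT is #P-hard when $d$ varies [30]. The Sobolev gradient method of [20] works on a grid. The kernel method of [31] has exponents free of $d$ when the smoothness grows with $d$, but its constants may be exponential in $d$. Triangular maps [3] and heat-flow maps are more tractable in high dimension, but they differ from $Q$ in general [29].

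Several of our tools have precedents.

- Transport maps are fitted by minimizing a relative entropy in [15], and this problem is convex for log-concave targets [23]. It is combined with Caffarelli's bounds in [21] for product measures, and it is studied as a gradient flow constrained to OT maps in [14]. Our functional modifies the relative entropy so that the constraint disappears and the conditioning becomes global.
- Our Markov chain is the proximal sampler of [25].
- Recursive Monte Carlo evaluation of a fixed point goes back at least to [22]. It underlies the multilevel Picard method for semilinear equations [19]. The Monge–Ampère equation is fully nonlinear, and those results do not apply to it.

#### 1.1.2 Comparison with existing works for MK quantiles estimation

The estimators of [4, 7, 18, 27, 28] are built from a sample of $\nu$, and the minimax rate for bi-Lipschitz maps is of order $n^{-1/d}$ in high dimension [18]. We use the score $-\nabla V$ instead of a sample. Proposition 3.1 shows that a change of this kind is unavoidable, even for $\kappa=2$. Corollary 3.2 gives the link with data: a strongly log-concave model that fits the score of $\nu$ also fits its quantile function, with no loss in the dimension.

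### 1.2 Organization of the paper

Section 2 describes the two algorithms, and Section 3 states the main results. Section 4 collects the properties of the objective function on which they rest. Section 5 lists the limits of our results and some open questions. The proofs are in the Appendix.

## 2 A new stochastic algorithm in a Sobolev space

### 2.1 Our approach

Throughout, $\mu=e^{-U}dx$ and $\nu=e^{-V}dy$ are probability measures with finite second moments. The functions $U$ and $V$ are smooth and, for a known $\kappa\ge2$,

$$
-I\preceq D^2U\preceq I\preceq D^2V\preceq\kappa I,\qquad \nabla V(0)=0. \tag{2.1}
$$

No bound on higher derivatives is assumed. We write $|\cdot|$ for the Euclidean and Frobenius norms.

Each of the following counts as one operation: an evaluation of $\nabla U$, of $\nabla V$ or of a difference $U(x)-U(x')$; an arithmetic operation or elementary function on real numbers; a scalar Gaussian or uniform draw. Diagonalizing a symmetric matrix counts as $O(d^3)$ operations.

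**The objective function.** Let $h:\mathbb R\to\mathbb R$ be the $C^2$ function that equals $-\log$ on $[\kappa^{-1/2},1]$ and is quadratic on each side of this interval. Then $1\le h''\le\kappa$ and $h'(0)=-2\sqrt\kappa$. Denote by $A^s$ and $A^a$ the symmetric and antisymmetric parts of a matrix $A$, and set

$$
\Psi(y,A)=V(y)+\operatorname{tr}h(A^s)+\tfrac12|A^a|^2,
\qquad
\mathcal E(T)=\int\Psi(T,DT)\,d\mu .
$$

The functional $\mathcal E$ is defined on the space $H^1(\mu)$ of all vector fields with $\|T\|_{H^1}^2=\int(|T|^2+|DT|^2)\,d\mu<\infty$. We shall see that its minimizer is $Q$.

We also write $\Psi_0(y,A)=\Psi(y,A)-\frac12|y|^2-\frac12|A|^2$. Its gradient is $(a(y),F(A))$, where

$$
a(y)=\nabla V(y)-y,\qquad F(A)=h'(A^s)-A^s .
$$

**Smoothing.** Fix $0<\sigma\le 1/(2\sqrt d)$. Let $X\sim\mu$ and $Z\sim\mathcal N(0,I)$ be independent, and let $\mu_\sigma$ be the law of $\Xi=X+\sigma Z$. For a vector field $f\in L^2(\mu_\sigma)$, define

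$$
Gf(x)=\mathbb E\,f(x+\sigma Z),\qquad Bf(x)=\sigma^{-1}\,\mathbb E\big[f(x+\sigma Z)Z^{\top}\big],
$$

$$
Rf(x,z)=\sigma^{-1}\big(f(x+\sigma z)-Gf(x)\big)-Bf(x)z .
$$

For fixed $x$, this splits $z\mapsto f(x+\sigma z)$ into a constant, a linear part and an orthogonal remainder. In particular, $G$ and $B$ are bounded from $L^2(\mu_\sigma)$ to $L^2(\mu)$. The identity $D(Gf)=Bf$ holds for smooth compactly supported $f$, and hence for all $f$ by density.

Put $\|Rf\|^2=\mathbb E|Rf(X,Z)|^2$. We equip $L^2(\mu_\sigma)$ with the Hilbert norm

$$
\|f\|_\sigma^2=\mathbb E|Gf(X)|^2+\sigma^{-2}\,\mathbb E|f(\Xi)-Gf(X)|^2=\|Gf\|_{H^1}^2+\|Rf\|^2, \tag{2.2}
$$

which satisfies

$$
\|f\|_{L^2(\mu_\sigma)}\le\|f\|_\sigma\le\sigma^{-1}\|f\|_{L^2(\mu_\sigma)}. \tag{2.3}
$$

The function that we actually minimize is

$$
\mathcal E_\sigma(f)=\mathcal E(Gf)+\tfrac12\|Rf\|^2=\tfrac12\|f\|_\sigma^2+\int\Psi_0(Gf,Bf)\,d\mu. \tag{2.4}
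$$

**The preconditioner.** Let $M$ be the following Markov kernel. From $\xi$, draw $X$ from its conditional law given $\Xi=\xi$, and move to $X+\sigma Z'$, where $Z'$ is a fresh standard Gaussian vector. The kernel $M$ preserves $\mu_\sigma$, and so does

$$
W=\sigma^2\sum_{j\ge0}(1-\sigma^2)^jM^j,
$$

which runs $M$ for a geometric number of steps.

Let $\Pi(\xi,\cdot)$ be the law of the pair obtained by drawing $\xi'$ from $W(\xi,\cdot)$, and then $(X,Z)$ from its conditional law given $\Xi=\xi'$. We shall use repeatedly that

$$
\int\Pi(\xi,\cdot)\,d\mu_\sigma(\xi)=\mu\otimes\mathcal N(0,I). \tag{2.5}
$$

By Proposition 4.3, the gradient of $\mathcal E_\sigma$ for the norm (2.2) is

$$
\nabla\mathcal E_\sigma(f)(\xi)=f(\xi)+\int\Theta_f\,d\Pi(\xi,\cdot),
\qquad
\Theta_f(x,z)=a(Gf(x))+\sigma^{-1}F(Bf(x))z. \tag{2.6}
$$

**The stochastic gradient.** Fix a batch size $m\ge d$. A *seed* $\omega$ consists of $m$ standard Gaussian vectors $Z'_1,\dots,Z'_m$ and $m$ streams of random numbers, all independent. The $i$-th stream drives a simulation of $\Pi$. For each starting point $\xi$, it produces a pair $(X_i(\xi),Z_i(\xi))$ with law $\Pi(\xi,\cdot)$. Set

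$$
\widehat Gf(x)=\frac1m\sum_{j=1}^mf(x+\sigma Z'_j),
\qquad
\widehat Bf(x)=\frac1{m\sigma}\sum_{j=1}^mf(x+\sigma Z'_j)\,Z_j'^{\top}\,\mathbf 1_{\{|Z'_j|^2\le\sqrt{md}\}} .
$$

Let $\widehat\Theta_f$ be defined as $\Theta_f$, with $\widehat G$ and $\widehat B$ in place of $G$ and $B$. Our estimate of (2.6) is

$$
\widehat\nabla_\omega(f)(\xi)=f(\xi)+\frac1m\sum_{i=1}^m\widehat\Theta_f\big(X_i(\xi),Z_i(\xi)\big).
$$

Given independent seeds $\omega_0,\dots,\omega_{K-1}$ and one more standard Gaussian vector $Z_0$, we define

$$
f_0=0,\qquad f_{k+1}=f_k-\kappa^{-1}\widehat\nabla_{\omega_k}(f_k),\qquad \widehat Q(x)=f_K(x+\sigma Z_0). \tag{2.7}
$$

> **Algorithm 1.** Evaluation of $f_{k+1}(\xi)$.
>
> 1. For $1\le i\le m$, simulate $(X_i,Z_i)$ from $\xi$ with the $i$-th stream of $\omega_k$.
> 2. Evaluate $f_k$ recursively at $\xi$ and at the $m^2$ points $X_i+\sigma Z'_j$.
> 3. Form $\widehat Gf_k(X_i)$ and $\widehat Bf_k(X_i)$, and return $f_k(\xi)-\kappa^{-1}\widehat\nabla_{\omega_k}(f_k)(\xi)$.

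The streams are generated when first needed, stored, and reused at every call. Each $f_k$ is therefore a single function. The Monte Carlo errors act as additive perturbations of a contraction, which is why they do not compound along the recursion.

### 2.2 The barycentric projection

Our second algorithm evaluates an entropic map in the sense of [28], which is also the target of [4]. Fix $0<\varepsilon\le1$. For a strongly convex function $g$, let

$$
\Lambda g(x)=\log\int e^{x\cdot y/\varepsilon-g(y)}\,dy .
$$

Let $b_g(x)=\varepsilon\nabla\Lambda g(x)$ be the mean of the probability density $p_{g,x}\propto e^{x\cdot y/\varepsilon-g(y)}$. Sinkhorn's iteration reads

$$
v_0=V,\qquad u_j=U+\Lambda v_j,\qquad v_{j+1}=V+\Lambda u_j. \tag{2.8}
$$

We approximate $Q(x)$ by the barycentric projection $b_{v_k}(x)$. Each mean $b_g(x)$ is estimated by averaging independent Langevin chains, whose drift $x/\varepsilon-\nabla g$ is itself estimated recursively through (2.8). The parameters are given in Section A.6.

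## 3 Main results

We use two assumptions, in addition to (2.1).

**Assumption 3.1.** The map $Q$ is a bijection of $\mathbb R^d$ whose inverse is $\sqrt\kappa$-Lipschitz.

**Assumption 3.2.** One has $\nabla U(0)=0$, $D^2U\succeq\alpha I$ and $D^2V\preceq\beta I$, where $\alpha>0$ and $\beta/\alpha\le\kappa$.

Caffarelli's contraction theorem [6, 10] states the following. If two smooth probability densities $e^{-U_1}$ and $e^{-U_2}$ satisfy $D^2U_1\preceq c_1I$ and $D^2U_2\succeq c_2I$ with $c_2>0$, then the OT map from the first to the second is $\sqrt{c_1/c_2}$-Lipschitz. Hence $Q$ is 1-Lipschitz under (2.1), and Assumption 3.2 implies Assumption 3.1.

Translating or dilating one of the measures changes $Q$ by the same affine map. So any two strongly log-concave and log-smooth measures with known modes can be normalized to satisfy (2.1) and Assumption 3.2. One can take for $\kappa$ the product of their condition numbers, or 2 if this product is smaller. Since $\nu$ has total variance between $d/\kappa$ and $d$, the parameter $\eta$ below is an error per coordinate. The letters $C$ and $c$ denote positive universal constants.

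**Theorem 3.1.** *Let Assumption 3.1 hold and let $0<\eta\le1$. Choose*

$$
\sigma=\frac{\eta}{10\sqrt d},\qquad K=\Big\lceil2\kappa\log\frac{20}\eta\Big\rceil,\qquad m=\Big\lceil d\Big(\frac{240\,\kappa}{\eta\sigma^3}\Big)^4\Big\rceil .
$$

*Then the map (2.7) satisfies*

$$
\mathbb E\int|\widehat Q-Q|^2\,d\mu\le\eta^2d .
$$

*If $X\sim\mu$ is independent of the seeds and of $Z_0$, the expected number of operations needed to evaluate $\widehat Q(X)$ is at most*

$$
(\kappa d/\eta)^{C\kappa\log(2/\eta)}. \tag{3.1}
$$

For fixed $\kappa$, the cost is polynomial in $d$ when $\eta$ is fixed, and it is $d^{O(\log d)}$ when $\eta=d^{-O(1)}$.

Theorem 3.1 does not require $\mu$ to be log-concave. Take for $\mu$ any distribution with $-I\preceq D^2U\preceq I$, and for $\nu$ the standard Gaussian. The theorem then computes the Gaussian rank map of this distribution, provided that its quantile function is $\sqrt\kappa$-Lipschitz.

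When $\eta$ is fixed, the dimension can be removed from the number of gradient evaluations altogether.

**Theorem 3.2.** *Let Assumption 3.2 hold and let $0<\eta\le1$. With suitable parameters, the algorithm of Section 2.2 returns, for each input $x$, a random vector $\widetilde Q(x)$ such that*

$$
\int\mathbb E|\widetilde Q(x)-Q(x)|^2\,d\mu(x)\le\eta^2d .
$$

*It uses at most $n=\exp\big((\kappa/\eta)^C\big)$ evaluations of $\nabla U$ and $\nabla V$, whatever the dimension, and $O(nd)$ other operations.*

**Corollary 3.1.** *Under Assumption 3.2, one can compute $W_2(\mu,\nu)$ within $\eta\sqrt d$, with probability at least $2/3$, in a number of operations bounded as in (3.1).*

The potential $V$ may also be replaced by an estimate.

**Corollary 3.2.** *Let Assumption 3.2 hold. Let $\nu'=e^{-V'}dy$ be a smooth probability density with $I\preceq D^2V'\preceq\beta I$, and let $Q'$ be its quantile function. Then*

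$$
\|Q'-Q\|_{H^1}\le\|\nabla V'-\nabla V\|_{L^2(\nu)} .
$$

Finally, it is essential that Algorithm 1 queries $V$ after it has seen the point $x$.

**Proposition 3.1.** *Let $d\ge2$ and $\mu=\mathcal N(0,I)$. Consider a randomized procedure that uses, in total, at most $2^{d-2}$ samples of $\nu$ and evaluations of $(V,\nabla V)$. Suppose that it then returns a map $\overline Q$ which has no further access to $\nu$. There is a target with $I\preceq D^2V\preceq2I$ and $\nabla V(0)=0$ for which*

$$
\mathbb E\,\|\overline Q-Q\|_{L^2(\mu)}\ge c\,d^{-9/2}.
$$

This lower bound covers every estimator based on a sample, as well as grids, truncated expansions and neural networks fitted in advance. On the same class, Theorem 3.1 reaches the accuracy $d^{-5}$ in time $d^{O(\log d)}$.

## 4 Properties of the objective function $\mathcal E_\sigma$

Assumption 3.1 is in force in this section. The first result characterizes $Q$ among all vector fields. Neither monotonicity nor a marginal constraint is imposed.

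**Proposition 4.1.** *For every $w\in H^1(\mu)$,*

$$
\int\big\langle\nabla\Psi(Q,DQ),(w,Dw)\big\rangle\,d\mu=0. \tag{4.1}
$$

*Consequently, for every $T\in H^1(\mu)$,*

$$
\tfrac12\|T-Q\|_{H^1}^2\le\mathcal E(T)-\mathcal E(Q)\le\tfrac\kappa2\|T-Q\|_{H^1}^2. \tag{4.2}
$$

The next result controls the bias due to smoothing. Its first inequality is a form of Kolesnikov's Sobolev estimate [24].

**Proposition 4.2.** *For every $v\in\mathbb R^d$, one has $\|Q(\cdot+v)-Q\|_{H^1}\le|v|$. The function $\mathcal E_\sigma$ has a unique minimizer $f_\sigma$, and*

$$
\|Gf_\sigma-Q\|_{H^1}^2+\|Rf_\sigma\|^2\le2\sigma^2d,\qquad \|f_\sigma\|_\sigma\le3\sqrt d. \tag{4.3}
$$

**Proposition 4.3.** *The gradient of $\mathcal E_\sigma$ for the norm $\|\cdot\|_\sigma$ is given by (2.6). The map $f\mapsto f-\kappa^{-1}\nabla\mathcal E_\sigma(f)$ is $(1-1/\kappa)$-Lipschitz for this norm. The kernel $\Pi$ can be simulated exactly, in $O(d\sigma^{-2})$ operations on average when the starting point has law $\mu_\sigma$.*

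**Proposition 4.4.** *Let $\delta=4\kappa\sigma^{-3}(d/m)^{1/4}$. For every fixed $f\in L^2(\mu_\sigma)$,*

$$
\Big(\mathbb E\,\big\|\widehat\nabla_\omega(f)-\nabla\mathcal E_\sigma(f)\big\|_\sigma^2\Big)^{1/2}\le\delta\,\big(\|f\|_\sigma+2\sqrt d\big).
$$

## 5 Conclusion and perspectives

MK quantiles, ranks and Wasserstein distances of well-conditioned log-concave measures can be computed in quasi-polynomial time, provided that the map is evaluated on demand from the potentials. These are complexity results. The constants are far too large for Algorithm 1 to be run as it stands, and we report no numerical experiments.

We do not obtain a bound that is polynomial in $d$ and $1/\eta$ jointly, nor a polynomial dependence on $\kappa$. Deciding whether such bounds hold is the main open question. Our guarantees are in $L^2(\mu)$, and $\widehat Q$ need not be monotone. The uniform and spherical uniform references of [4] are not covered, because their potentials are not smooth on $\mathbb R^d$. They would require a version of Proposition 4.1 with weights that degenerate at the boundary.

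## Appendix

## A Proofs of the main results

We record two elementary facts.

First, if $g$ is a convex $C^1$ function on $\mathbb R$, then $S\mapsto\operatorname{tr}g(S)$ is convex on symmetric matrices, with gradient $g'(S)$. Apply this to $h(s)-s^2/2$ and to $\kappa s^2/2-h(s)$. Together with (2.1), it shows that $\Psi$ is 1-strongly convex and $\kappa$-smooth. Hence

$$
\Psi_0\text{ is convex},\qquad \nabla\Psi_0\text{ is }(\kappa-1)\text{-Lipschitz},\qquad |\nabla\Psi_0(0,0)|=2\sqrt{\kappa d}. \tag{A.1}
$$

Second, let $Y$ have density proportional to $e^{-\ell}$, where $\ell$ is smooth and $\lambda$-strongly convex with minimizer $y_0$. Integration by parts gives $\mathbb E[(Y-y_0)\cdot\nabla\ell(Y)]=d$. Therefore

$$
\mathbb E|Y-y_0|^2\le d/\lambda,\qquad \mathbb E\,\ell(Y)-\min\ell\le d. \tag{A.2}
$$

### A.1 Proof of Proposition 4.1

The map $Q$ is bi-Lipschitz and is the gradient of a convex function. Almost everywhere, $DQ$ is symmetric with spectrum in $[\kappa^{-1/2},1]$, an interval on which $h=-\log$. Thus

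$$
\nabla\Psi(Q,DQ)=\big(\nabla V(Q),\,-(DQ)^{-1}\big)\quad\text{a.e.}
$$

By (A.2), $\int|Q|^2d\mu=\int|y|^2d\nu\le d$. Hence $\|Q\|_{H^1}^2\le2d$, and $\nabla\Psi(Q,DQ)\in L^2(\mu)$.

Let $w$ be smooth with compact support. The field $v=w\circ Q^{-1}$ is Lipschitz with compact support, and $Dw=Dv(Q)\,DQ$ almost everywhere. Since $DQ$ is symmetric,

$$
\big\langle(DQ)^{-1},Dw\big\rangle=\operatorname{tr}\big(Dw\,(DQ)^{-1}\big)=(\operatorname{div}v)(Q).
$$

As $Q\#\mu=\nu$, the left-hand side of (4.1) equals

$$
\int(\nabla V\cdot v-\operatorname{div}v)\,e^{-V}dy=-\int\operatorname{div}(v\,e^{-V})\,dy=0 .
$$

Smooth compactly supported fields are dense in $H^1(\mu)$, by truncation and mollification. This proves (4.1).

To obtain (4.2), integrate the strong convexity and smoothness inequalities of $\Psi$ at $(Q,DQ)$. The first-order term vanishes by (4.1) with $w=T-Q$. ∎

### A.2 Proof of Proposition 4.2

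The change of variables formula gives $e^{-U}=e^{-V(Q)}\det DQ$ almost everywhere, that is, $\Psi(Q,DQ)=U$. Since $D^2U\preceq I$ and $\int\nabla U\,d\mu=0$,

$$
\mathcal E\big(Q(\cdot+v)\big)-\mathcal E(Q)=\int\big(U(x+v)-U(x)\big)\,d\mu(x)\le\tfrac12|v|^2. \tag{A.3}
$$

The first claim now follows from (4.2).

By (2.4) and (A.1), $\mathcal E_\sigma$ is continuous and strongly convex, so it has a unique minimizer. We use $Q$ as a competitor. The field $GQ$ is an average of translates of $Q$, so Jensen's inequality and (A.3) give

$$
\mathcal E(GQ)\le\mathcal E(Q)+\tfrac12\sigma^2d .
$$

For fixed $x$, the function $z\mapsto RQ(x,z)$ has Gaussian mean zero. Its Jacobian is $DQ(x+\sigma z)-BQ(x)$, and $BQ(x)=\mathbb E\,DQ(x+\sigma Z)$. By the Gaussian Poincaré inequality, and because the mean minimizes the quadratic deviation,

$$
\mathbb E|RQ(x,Z)|^2\le\mathbb E|DQ(x+\sigma Z)-BQ(x)|^2\le\mathbb E|DQ(x+\sigma Z)-DQ(x)|^2 .
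$$

Integrating against $\mu$ and using the first claim, we get $\|RQ\|^2\le\sigma^2d$. Therefore, by (4.2),

$$
\tfrac12\|Gf_\sigma-Q\|_{H^1}^2+\tfrac12\|Rf_\sigma\|^2\le\mathcal E_\sigma(f_\sigma)-\mathcal E(Q)\le\mathcal E_\sigma(Q)-\mathcal E(Q)\le\sigma^2d .
$$

This is the first half of (4.3). With (2.2) and $\|Q\|_{H^1}^2\le2d$, it gives $\|f_\sigma\|_\sigma\le(1+\sigma)\sqrt{2d}\le3\sqrt d$. ∎

### A.3 Proof of Proposition 4.3

*The gradient.* Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\mu_\sigma)$. We have $Mg(\xi)=\mathbb E[Gg(X)\mid\Xi=\xi]$, so that $\mathbb E[Gf(X)\cdot Gg(X)]=\langle f,Mg\rangle$. Thus $M$ is self-adjoint with $0\preceq M\preceq I$, and (2.2) gives

$$
\langle f,g\rangle_\sigma=\big\langle f,\ \sigma^{-2}\big(I-(1-\sigma^2)M\big)g\big\rangle=\langle f,W^{-1}g\rangle .
$$

The derivative of $f\mapsto\int\Psi_0(Gf,Bf)\,d\mu$ in the direction $g$ is

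$$
\mathbb E\big[a(Gf(X))\cdot Gg(X)+\langle F(Bf(X)),Bg(X)\rangle\big]=\mathbb E\big[\Theta_f(X,Z)\cdot g(\Xi)\big].
$$

With $\theta(\xi)=\mathbb E[\Theta_f(X,Z)\mid\Xi=\xi]$, this equals $\langle\theta,g\rangle=\langle W\theta,g\rangle_\sigma$. Since $W\theta(\xi)=\int\Theta_f\,d\Pi(\xi,\cdot)$, formula (2.6) follows.

*The contraction.* By (2.2), the linear map $f\mapsto(Gf,Bf)$ has norm at most one from $\|\cdot\|_\sigma$ to $L^2(\mu)$. By (2.4) and (A.1), $\mathcal E_\sigma$ is therefore 1-strongly convex and $\kappa$-smooth. For such a function on a Hilbert space, a gradient step of size $1/\kappa$ is a $(1-1/\kappa)$-contraction.

*The simulation.* Given $\Xi=\xi$, the vector $Z$ has density proportional to $\exp(-|z|^2/2-U(\xi-\sigma z))$, and $X=\xi-\sigma Z$. Write

$$
U(\xi-\sigma z)=U(\xi)-\sigma z\cdot\nabla U(\xi)+r(z),\qquad |r(z)|\le\tfrac12\sigma^2|z|^2 .
$$

Propose $z$ from the Gaussian density proportional to $\exp\big(-\frac12(1-\sigma^2)|z|^2+\sigma z\cdot\nabla U(\xi)\big)$. Accept it with probability $\exp(-r(z)-\frac12\sigma^2|z|^2)\le1$. This rejection sampler is exact.

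Let $p_\sigma$ be the density of $\mu_\sigma$, and let $s=\sigma^2/(1-\sigma^2)$. The expected number of proposals is the ratio of the normalizing constants,

$$
(1-\sigma^2)^{-d/2}\ e^{s|\nabla U(\xi)|^2/2}\ \frac{e^{-U(\xi)}}{p_\sigma(\xi)} .
$$

Its average over $\xi\sim\mu_\sigma$ is $(1-\sigma^2)^{-d/2}\int e^{s|\nabla U|^2/2}\,d\mu$.

To bound this integral, note that $U(x-v)\le U(x)-v\cdot\nabla U(x)+|v|^2/2$. Since $e^{-U(\cdot-v)}$ has integral one, it follows that $\int e^{v\cdot\nabla U}d\mu\le e^{|v|^2/2}$. Averaging over $v\sim\mathcal N(0,sI)$ gives $\int e^{s|\nabla U|^2/2}d\mu\le(1-s)^{-d/2}$. The average number of proposals is thus at most $(1-2\sigma^2)^{-d/2}\le2$.

One simulation of $\Pi$ makes $\sigma^{-2}$ conditional draws on average. When the starting point has law $\mu_\sigma$, each of these draws is made at a point of law $\mu_\sigma$. This proves the bound on the cost. ∎

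### A.4 Proof of Proposition 4.4

Put $\rho^2=\sqrt{md}$ and $\vartheta=\sqrt{d/m}$. Fix $x$, and let $N_x=\mathbb E|f(x+\sigma Z)|^2$.

The estimate $\widehat Gf(x)$ is unbiased, with variance at most $N_x/m$. The variance of $\widehat Bf(x)$ is at most $\rho^2N_x/(m\sigma^2)$. For every unit vector $u$,

$$
\mathbb E\big[(u\cdot Z)^2\mathbf 1_{\{|Z|>\rho\}}\big]\le\rho^{-2}\,\mathbb E\big[(u\cdot Z)^2|Z|^2\big]=(d+2)/\rho^2 .
$$

Applying the Cauchy–Schwarz inequality row by row, we see that the squared bias of $\widehat Bf(x)$ is at most $(d+2)N_x/(\rho^2\sigma^2)$. Now $1/m\le\vartheta$, $\rho^2/m=\vartheta$ and $(d+2)/\rho^2\le3\vartheta$. Integrating in $x$ gives

$$
\mathbb E\int\big(|\widehat Gf-Gf|^2+|\widehat Bf-Bf|^2\big)\,d\mu\le5\vartheta\sigma^{-2}\|f\|_{L^2(\mu_\sigma)}^2. \tag{A.4}
$$

Let $\Xi\sim\mu_\sigma$ be independent of the seed, and write $P_i=(X_i(\Xi),Z_i(\Xi))$. At the point $\Xi$, the error $\widehat\nabla_\omega(f)-\nabla\mathcal E_\sigma(f)$ is $e_1+e_2$, where

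$$
e_1=\frac1m\sum_{i=1}^m(\widehat\Theta_f-\Theta_f)(P_i),
\qquad
e_2=\frac1m\sum_{i=1}^m\Big(\Theta_f(P_i)-\int\Theta_f\,d\Pi(\Xi,\cdot)\Big).
$$

By (2.5), each $P_i$ has law $\mu\otimes\mathcal N(0,I)$, and it is independent of $Z'_1,\dots,Z'_m$. For any vector $y$ and matrix $A$,

$$
\mathbb E|y+\sigma^{-1}AZ|^2\le\sigma^{-2}(|y|^2+|A|^2).
$$

Minkowski's inequality, (A.1), (A.4) and (2.3) therefore give

$$
(\mathbb E|e_1|^2)^{1/2}\le\kappa\sigma^{-2}\sqrt{5\vartheta}\,\|f\|_\sigma .
$$

Given $\Xi$, the terms of $e_2$ are independent and centered. By (A.1) and (2.2),

$$
(\mathbb E|e_2|^2)^{1/2}\le m^{-1/2}\sigma^{-1}\big(2\sqrt{\kappa d}+\kappa\|f\|_\sigma\big)\le\kappa\sigma^{-2}\sqrt\vartheta\,\big(\|f\|_\sigma+2\sqrt d\big).
$$

Adding the two bounds controls the error in $L^2(\mu_\sigma)$. Passing to the norm $\|\cdot\|_\sigma$ costs one more factor $\sigma^{-1}$, by (2.3). Since $\sqrt5+1\le4$, the result follows. ∎

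### A.5 Proof of Theorem 3.1

*Accuracy.* The choice of $m$ ensures that $\delta\le\eta/60$. Let $r_k=(\mathbb E\|f_k-f_\sigma\|_\sigma^2)^{1/2}$, so that $r_0\le3\sqrt d$ by (4.3).

The function $f_k$ depends only on $\omega_0,\dots,\omega_{k-1}$. We may therefore apply Proposition 4.4 conditionally on these seeds. Since $f_\sigma$ is the fixed point of the contraction of Proposition 4.3,

$$
r_{k+1}\le\Big(1-\frac1\kappa\Big)r_k+\frac\delta\kappa\big(r_k+5\sqrt d\big)\le\Big(1-\frac1{2\kappa}\Big)r_k+\frac{5\delta\sqrt d}\kappa .
$$

Hence

$$
r_K\le3\sqrt d\,e^{-K/(2\kappa)}+10\,\delta\sqrt d\le\eta\sqrt d/3 .
$$

Now write

$$
\widehat Q(X)-Q(X)=\big[f_K(X+\sigma Z_0)-Gf_K(X)\big]+G(f_K-f_\sigma)(X)+\big[Gf_\sigma(X)-Q(X)\big].
$$

By (2.2) and (4.3), the three terms have $L^2$ norms at most $\sigma(r_K+3\sqrt d)$, $r_K$ and $\sigma\sqrt{2d}$. As $\sigma\le\eta/10$, their sum is at most $\eta\sqrt d$.

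*Cost.* Let $c_k$ be the expected cost of evaluating $f_k$ at a point of law $\mu_\sigma$ that is independent of $\omega_0,\dots,\omega_{k-1}$.

To evaluate $f_{k+1}$ at such a point, Algorithm 1 calls $f_k$ at $m^2+1$ points. By (2.5), each of them has law $\mu_\sigma$. They are functions of the starting point and of $\omega_k$ alone, so they are independent of $\omega_0,\dots,\omega_{k-1}$. With Proposition 4.3, we obtain

$$
c_{k+1}\le(m^2+1)\,c_k+C\big(md\sigma^{-2}+m^2d^2+md^3\big),\qquad c_0\le Cd .
$$

In particular, the recursion terminates almost surely. The point $X+\sigma Z_0$ has law $\mu_\sigma$, so the expected cost of $\widehat Q(X)$ is $c_K+O(d)$. Since $m\le(\kappa d/\eta)^C$ and $K\le C\kappa\log(2/\eta)$, the bound (3.1) follows. ∎

### A.6 Proof of Theorem 3.2

Take $\varepsilon=\eta^2/16$ and $k=\lceil8\kappa^{3/2}\eta^{-2}\varepsilon^{-2}\rceil$. We use two classical facts about a $\lambda$-strongly log-concave measure $p$, see [2]. Its covariance is at most $\lambda^{-1}I$ (Brascamp–Lieb), and $W_2^2(q,p)\le2\lambda^{-1}\mathrm{KL}(q|p)$ for every $q$ (Talagrand).

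Since $D^2\Lambda g(x)=\varepsilon^{-2}\operatorname{Cov}(p_{g,x})$, an induction in the spirit of [10] shows that every $g\in\{u_j,v_j\}$ satisfies

$$
\kappa^{-1}I\preceq D^2g\preceq LI,\qquad L=2\kappa\varepsilon^{-2}. \tag{A.5}
$$

**Step 1: the marginals converge.** We reprove the $1/k$ bound of [26] in our setting. Let

$$
\pi_j=e^{x\cdot y/\varepsilon-u_j(x)-v_j(y)}\,dx\,dy,\qquad \pi'_j=e^{x\cdot y/\varepsilon-u_j(x)-v_{j+1}(y)}\,dx\,dy .
$$

Their marginals have the form $(\mu,\nu_j)$ and $(\mu_j,\nu)$ respectively. The density $d\pi_j/d\pi'_j$ depends only on $y$, and $d\pi_{j+1}/d\pi'_j$ depends only on $x$. By the data processing inequality,

$$
\mathrm{KL}(\nu_j|\nu)=\mathrm{KL}(\pi_j|\pi'_j)\ge\mathrm{KL}(\mu|\mu_j)=\mathrm{KL}(\pi_{j+1}|\pi'_j)\ge\mathrm{KL}(\nu_{j+1}|\nu).
$$

Put $\mathcal J(v)=\int\Lambda v\,d\mu+\int v\,d\nu$. Then

$$
\mathcal J(v_j)-\mathcal J(v_{j+1})=\mathrm{KL}(\mu|\mu_j)+\mathrm{KL}(\nu|\nu_j)\ge\mathrm{KL}(\nu_{j+1}|\nu).
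$$

Summing over $j$ gives $k\,\mathrm{KL}(\nu_k|\nu)\le\mathcal J(V)-\mathcal J(v_k)$.

Let $\bar y$ be the mean of $\nu$. The Brascamp–Lieb inequality and Jensen's inequality give, respectively,

$$
\Lambda V(x)\le\frac{x\cdot\bar y}\varepsilon+\frac{|x|^2}{2\varepsilon^2},\qquad \Lambda v_k(x)\ge\frac{x\cdot\bar y}\varepsilon+\int(V-v_k)\,d\nu .
$$

As $\int|x|^2d\mu\le\kappa d$ by (A.2), we get $\mathcal J(V)-\mathcal J(v_k)\le\kappa d/(2\varepsilon^2)$. Talagrand's inequality then yields

$$
W_2^2(\nu_k,\nu)\le\frac{\kappa d}{k\varepsilon^2}. \tag{A.6}
$$

**Step 2: the barycentric projection is close to $Q$.** Let $(X,Y)\sim\pi_k$ and $\psi=\varepsilon v_k$. Given $X$, the law of $Y$ is $p_{v_k,X}$. The second inequality in (A.2) gives

$$
\mathbb E[\psi(Y)+\psi^*(X)-X\cdot Y]\le\varepsilon d .
$$

By Young's inequality, every coupling $(X',Y')$ of $\mu$ and $\nu_k$ therefore satisfies $\mathbb E[X'\cdot Y']\le\mathbb E[X\cdot Y]+\varepsilon d$.

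We now argue as in [16]. Write $Q=\nabla\varphi$ and $\Gamma(x,y)=\varphi(x)+\varphi^*(y)-x\cdot y$. Since $\varphi^*$ is 1-strongly convex and $\sqrt\kappa$-smooth,

$$
\tfrac12|y-Q(x)|^2\le\Gamma(x,y)\le\tfrac{\sqrt\kappa}2|y-Q(x)|^2 .
$$

Choose $(X',Y')$ such that $(Q(X'),Y')$ is an optimal coupling of $\nu$ and $\nu_k$. Then $\mathbb E\,\Gamma(X,Y)\le\mathbb E\,\Gamma(X',Y')+\varepsilon d$. By Jensen's inequality and (A.6),

$$
\int|b_{v_k}-Q|^2\,d\mu\le\mathbb E|Y-Q(X)|^2\le\frac{\kappa^{3/2}d}{k\varepsilon^2}+2\varepsilon d\le\frac{\eta^2d}4. \tag{A.7}
$$

**Step 3: recursive evaluation.** Below, $P$ denotes a quantity at most $(\kappa/\eta)^C$, which may change from line to line.

By (A.5) and (A.2), a vector $Y\sim p_{g,x}$ satisfies

$$
\|Y\|_{L^2}\le P\big(|x|+|\nabla g(0)|+\sqrt d\big).
$$

Apply this at $x=0$ along the iteration (2.8). It shows that $|\nabla g(0)|\le D:=P^{2k+1}\sqrt d$ for every $g$ up to $v_k$.

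Call a randomized routine *$t$-accurate* for a vector field if, on each input $y$, it returns the value of the field with $L^2$ error at most $t(|y|+D)$. Suppose that we have a $t$-accurate routine $\widehat{\nabla g}$, with $t\le1/(2\kappa)$. Fix $\tau\in(0,1/2)$, set $s=\tau^2/L$, and run the chain

$$
y_0=0,\qquad y_{l+1}=y_l-s\big(\widehat{\nabla g}(y_l)-x/\varepsilon\big)+\sqrt{2s}\,\zeta_l .
$$

The $\zeta_l$ are independent standard Gaussian vectors, and each call uses fresh randomness. Let $\bar y_l$ be the same chain with the exact gradient and the same $\zeta_l$. By Theorem 1 of [12], under (A.5) and for $s\le1/L$,

$$
W_2\big(\mathrm{law}(\bar y_l),p_{g,x}\big)\le(1-s/\kappa)^l\,\|Y\|_{L^2}+2\kappa L\sqrt{sd}. \tag{A.8}
$$

In particular, $\|\bar y_l\|_{L^2}\le P(|x|+D)$ for all $l$.

The exact gradient step is a $(1-s/\kappa)$-contraction. So $\Delta_l=\|y_l-\bar y_l\|_{L^2}$ satisfies

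$$
\Delta_{l+1}\le(1-s/\kappa)\Delta_l+st\big(\Delta_l+P(|x|+D)\big),
$$

which gives $\Delta_l\le Pt(|x|+D)$.

Stop the chain at $l=\lceil\kappa s^{-1}\log(1/\tau)\rceil$, and average $\lceil\tau^{-2}\rceil$ independent runs. By (A.8), the bias of this estimate of $b_g(x)$ is at most $P(t+\tau)(|x|+D)$. Its standard deviation is at most $P\tau(|x|+D)$. We have thus built a $P(t+\tau)$-accurate routine for $b_g$, which makes at most $P\tau^{-5}$ calls to $\widehat{\nabla g}$.

By (2.8),

$$
\nabla u_j=\nabla U+b_{v_j}/\varepsilon,\qquad \nabla v_{j+1}=\nabla V+b_{u_j}/\varepsilon .
$$

Start from the exact gradient of $v_0=V$, and apply the construction $2k+1$ times. This gives a $P^{2k+1}\tau$-accurate routine $\widetilde Q$ for $b_{v_k}$.

Since $k\le P$, we can choose $\tau=\exp(-(\kappa/\eta)^C)$ so that two conditions hold. All intermediate accuracies are below $1/(2\kappa)$, and $P^{2k+1}\tau(\sqrt{\kappa d}+D)\le\eta\sqrt d/2$. Together with (A.7), this proves the error bound.

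The number of gradient evaluations is at most $(P\tau^{-5})^{2k+1}\le\exp((\kappa/\eta)^C)$, after enlarging $C$. Each of them comes with $O(d)$ other operations. ∎

### A.7 Proofs of the corollaries

*Proof of Corollary 3.1.* Let $X_1,\dots,X_N$ be independent with law $\mu$, where $N=\lceil C\kappa^2\eta^{-4}\rceil$. Let $\widehat Q$ be given by Theorem 3.1 with accuracy $\eta/7$. Return

$$
\Big(\frac1N\sum_{i=1}^N|\widehat Q(X_i)-X_i|^2\Big)^{1/2}.
$$

By the triangle inequality and Markov's inequality, replacing $\widehat Q$ by $Q$ changes this number by at most $\eta\sqrt d/2$, except with probability $4/49$.

Integration by parts, as in (A.2), gives $\mathbb E|Q(X)-X|^4\le C\kappa^2d^2$. By Chebyshev's inequality, the resulting number is then within $\eta\sqrt d/2$ of $W_2(\mu,\nu)$, except with probability $1/20$.

A point whose law is within total variation $1/(20N)$ of $\mu$ can be drawn in time polynomial in $d$, $\kappa$ and $N$ [11]. Use such points in place of the $X_i$. Stop the computation if it exceeds twenty times the bound on its expected cost for exact samples. Each of these two changes adds at most $1/20$ to the probability of failure, which remains below $1/3$. ∎

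*Proof of Corollary 3.2.* Let $\mathcal E'$ be the functional built with $V'$. Caffarelli's bounds hold for $Q'$, and the proof of (4.1) does not depend on the location of the mode. So the derivative of $\mathcal E'$ vanishes at $Q'$. By (4.1), its derivative at $Q$ is

$$
w\mapsto\int(\nabla V'-\nabla V)(Q)\cdot w\,d\mu .
$$

Strong convexity, applied with $w=Q-Q'$, gives

$$
\|Q-Q'\|_{H^1}^2\le\|\nabla V'-\nabla V\|_{L^2(\nu)}\,\|Q-Q'\|_{L^2(\mu)} .
$$

The result follows. ∎

### A.8 Proof of Proposition 3.1

Let $\nu_0=\mathcal N(0,\frac23I)$. Let $\chi:\mathbb R\to[0,1]$ be smooth and even, equal to 0 on $[-\frac12,\frac12]$ and to 1 outside $[-1,1]$. For an odd function $\mathsf s:\{\pm1\}^d\to\{\pm1\}$, define

$$
g_{\mathsf s}(y)=\mathsf s(\operatorname{sign}y)\prod_{i=1}^d\chi(d\,y_i),\qquad d\nu_{\mathsf s}=(1+\tau g_{\mathsf s})\,d\nu_0,\qquad \tau=c\,d^{-3}.
$$

The function $g_{\mathsf s}$ is smooth and odd, and it vanishes near the coordinate hyperplanes. It satisfies $|\nabla g_{\mathsf s}|\le Cd^{3/2}$ and $\|D^2g_{\mathsf s}\|_{\rm op}\le Cd^3$. For $c$ small enough, $\nu_{\mathsf s}$ is therefore a probability measure in the required class.

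The density of $\mathcal N(0,\frac23)$ is below $1/2$, so $\int g_{\mathsf s}^2\,d\nu_0\ge(1-1/d)^d\ge1/4$. Suppose that $\mathsf s$ and $\mathsf s'$ differ on at least half of the orthants. Testing against the Lipschitz function $g_{\mathsf s}-g_{\mathsf s'}$ gives

$$
\|Q_{\mathsf s}-Q_{\mathsf s'}\|_{L^2(\mu)}\ge W_1(\nu_{\mathsf s},\nu_{\mathsf s'})\ge\frac{\tau\int(g_{\mathsf s}-g_{\mathsf s'})^2\,d\nu_0}{Cd^{3/2}}\ge c\,d^{-9/2}. \tag{A.9}
$$

Draw $\mathsf s$ uniformly at random. There are $2^{d-1}$ pairs of opposite orthants, and at least half of them contain no sample and no query point. The likelihood of the transcript of the procedure does not involve the values of $\mathsf s$ on these pairs. Let $\mathsf s'$ be obtained from $\mathsf s$ by changing the sign on all of them. Then $(\mathsf s,\overline Q)$ and $(\mathsf s',\overline Q)$ have the same law. By (A.9) and the triangle inequality,

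$$
2\,\mathbb E\|\overline Q-Q_{\mathsf s}\|_{L^2(\mu)}\ge c\,d^{-9/2}.
$$

The same bound therefore holds for at least one value of $\mathsf s$. ∎
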